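# Asymptotic Betti numbers of projective varieties and the roots of Eulerian polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the leading term of the graded Betti table of an arbitrary projective scheme under increasingly positive embeddings, over any field. After normalization the table converges to an explicit limit that depends only on the dimension. The limit is pure: one row dominates at a time, and the dominant row changes at points given by the roots of the Eulerian polynomial. This proves the normal distribution conjecture of Ein, Erman and Lazarsfeld for the middle row of every variety of odd dimension. We also show that the conjecture is false in general. It fails for the Veronese embeddings of $\mathbb P^n$ for every $n\ge3$.

## 1. Introduction

Let $X$ be a projective scheme of dimension $n\ge1$ over a field $\mathbf k$. Let $A$ be an ample line bundle, $P$ any line bundle, and $\mathcal B$ a coherent sheaf with $n$-dimensional support. The main case is $\mathcal B=\mathcal O_X$. For $d\gg0$ put

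$$L_d=A^d\otimes P,\qquad V=H^0(L_d),\qquad M=\bigoplus_{q\ge0}H^0(\mathcal B\otimes L_d^q).$$

Write $v=r+1=\dim V$ and $h=\dim M_1$. The Betti number in column $p$ and row $q$ is

$$k_{p,q}=\dim\operatorname{Tor}_p^{\operatorname{Sym}V}(M,\mathbf k)_{p+q}.$$

### Previous results

Let $X$ be a smooth complex variety, $\mathcal B=\mathcal O_X$ and $1\le q\le n$. Ein and Lazarsfeld [EL1] proved that $k_{p,q}\ne0$ for $C_1d^{q-1}\le p\le r-C_2d^{n-1}$; see also [EEL2]. Park [Pa] proved the complementary asymptotic vanishing theorem. Conca, Juhnke-Kubitzke and Welker [CJW] proved analogous nonvanishing theorems for barycentric and edgewise subdivisions, the latter being Gröbner degenerations of Veronese rings. Thus almost every entry in rows $1,\dots,n$ is nonzero.

Much less is known about the size of these entries. Ein, Erman and Lazarsfeld [EEL1] posed the problem of finding their asymptotics, singled out $\mathbb P^2$ as an already challenging case, and made the following conjecture.

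**Conjecture** [EEL1, Conjecture B]. *Let $X$ be smooth, $\mathcal B=\mathcal O_X$ and $1\le q\le n$. There is a function $F_q(d)$ such that $F_q(d)\,k_{p,q}\to\exp(-\alpha^2/2)$ whenever $d\to\infty$ and $(2p-r)/\sqrt r\to\alpha$.*

They proved it for curves. Erman [Er1] showed that the Betti table of a curve is asymptotically pure, which answers [EL1, Problem 7.4] on Boij–Söderberg decompositions in dimension one.

For $n\ge2$, the best estimates I know are non-matching bounds for each row [EL2, §3] and Erman's bounds [Er2] for the column sums. For $\mathbb P^n$ the latter read

$$N^{-n}\binom Np\le\sum_qk_{p,q}\le N^n\binom Np,\qquad N=r-n.$$

Analogues of the conjecture have been studied for random Betti tables [EEL1], random flag complexes [EY], and semi-ample growth on Hirzebruch surfaces [Br]. To my knowledge, no case of the conjecture itself with $n\ge2$ had been proved or disproved.

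### New results

Put

$$D=x(1-x)\frac{d}{dx},\qquad \chi_n(x)=D^n(1-x).$$

The polynomial $\chi_n$ has degree $n+1$ and simple roots $0=\xi_{n,0}<\xi_{n,1}<\dots<\xi_{n,n}=1$. The numbers $-\xi_{n,i}/(1-\xi_{n,i})$ with $0<i<n$ are the roots of the $n$-th Eulerian polynomial (see §2). Define

$$f_{n,q}(x)=\begin{cases}|\chi_n(x)|&\text{if }1\le q\le n\text{ and }\xi_{n,q-1}\le x\le\xi_{n,q},\\0&\text{otherwise.}\end{cases}$$

**Theorem A.** *Fix $q\ge0$. If $d\to\infty$ and $p/r\to x\in(0,1)$, then*

$$\frac{k_{p,q}}{h\binom{r+1}{p+q}}\longrightarrow f_{n,q}(x).$$

Since $f_{n,q}$ is continuous, the convergence is uniform when $p/r$ stays in a compact subset of $(0,1)$.

For example, $\chi_2=-x(1-x)(1-2x)$. So on every surface, with $\mathcal B=\mathcal O_X$,

$$k_{p,1}\sim(1-x)(1-2x)\,r\binom rp\quad\left(x<\tfrac12\right),\qquad k_{p,2}\sim(1-x)(2x-1)\,r\binom r{p+1}\quad\left(x>\tfrac12\right),$$

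and in each range the other row is of smaller order. For threefolds, $\chi_3=-x(1-x)(1-6x+6x^2)$, and the dominant row changes at $x=\frac12\pm\frac1{2\sqrt3}$.

**Corollary B.**

1. *If $n$ is odd, the Conjecture holds for $q=(n+1)/2$. For $\mathcal B=\mathcal O_X$ and $(2p-r)/\sqrt r\to\alpha$,*
$$k_{p,q}\sim|\chi_n(\tfrac12)|\;2^{r+1}\sqrt{2r/\pi}\;\exp(-\alpha^2/2).$$
2. *Suppose $M$ is Cohen–Macaulay for $d\gg0$, as for Veronese embeddings of $\mathbb P^n$. In the Boij–Söderberg decomposition of its Betti table, a proportion $1-o(1)$ of the multiplicity is carried by pure tables whose degree sequences are $\{0,\dots,v\}\setminus\{g_0,\dots,g_n\}$ with $g_i=(\xi_{n,i}+o(1))v$.*

**Theorem C.** *Let $n\ge3$, $X=\mathbb P^n$, $L_d=\mathcal O(d)$ and $\mathcal B=\mathcal O$. There is $c>0$ such that for $d\gg0$,*

$$\sum_pk_{p,n}\le2^r\exp(-cd^{n-1}).$$

*If $(2p-r)/\sqrt r\to\alpha$ and $(2p'-r)/\sqrt r\to\alpha'<\alpha$, then $k_{p',n}/k_{p,n}\to0$. Hence the Conjecture is false in every dimension $n\ge3$.*

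At the transition points $\xi_{n,i}$, Theorem A gives only an upper bound. For even $n$ the center $x=\frac12$ is such a point. In particular, we do not decide the Conjecture for surfaces.

### Method

We prove Theorem A by induction on $n$, in three steps.

- A degeneration reduces the theorem to one family of modules on $(\mathbb P^1)^n$ (§3). This follows the local-to-global approach of [CJW], but uses large boxes in place of the unimodular simplices of an edgewise subdivision.
- The Betti numbers of a Segre product with $\mathbb P^1$ are controlled by how far the rows of the original table are from being semistable modules over an exterior algebra (§4).
- An almost pure table has almost semistable rows (§5). This closes the induction.

Induction through products with $\mathbb P^1$ also appears in [Pa]. The third step uses the pairing of resolutions with supernatural bundles, due to Eisenbud and Schreyer [ES]. The proof of Theorem C, in §7, is independent of Theorem A.

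## 2. Preliminaries

Betti numbers are unchanged by field extension, so we assume $\mathbf k$ is algebraically closed. We write $y_+=\max(y,0)$ and $y_-=\max(-y,0)$.

### The polynomials $\chi_n$

The substitution $z=-x/(1-x)$ turns $1/(1-z)$ into $1-x$ and $z\,d/dz$ into $D$. Hence $\chi_n(x)$ is the value at $z=-x/(1-x)$ of the rational function

$$\sum_{q\ge1}q^nz^q=\frac{zE_n(z)}{(1-z)^{n+1}},\tag{1}$$

where $E_n$ is the Eulerian polynomial.

We have $\chi_1=-x(1-x)$. By Rolle's theorem and induction, the roots of $\chi_n$ are as described above, and $\xi_{n,q-1}<\xi_{n+1,q}<\xi_{n,q}$ for $1\le q\le n$. Since $\chi_n=-x+O(x^2)$, its sign on $(\xi_{n,q-1},\xi_{n,q})$ is $(-1)^q$. On this interval $f_{n,q}$ increases up to $\xi_{n+1,q}$ and then decreases. Therefore $\sum_q(-1)^qf_{n,q}=\chi_n$, and away from the roots of $\chi_n$,

$$f_{n+1,q}=(Df_{n,q})_++(Df_{n,q-1})_-.\tag{2}$$

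### Koszul complexes

Let $W$ be a vector space of dimension $w$, and let $M=\bigoplus_{q\ge0}M_q$ be a graded $\operatorname{Sym}W$-module with finite-dimensional pieces. We index its Koszul complex by internal degree:

$$C_j^q=\Lambda^{j-q}W\otimes M_q,\qquad\partial_j^q:C_j^q\to C_j^{q+1}.$$

The cohomology is $K_j^q(M)=\operatorname{Tor}_{j-q}(M,\mathbf k)_j$. Contraction by $W^*$ anticommutes with $\partial$. So each row $K^q=\bigoplus_jK_j^q$ is a graded module over $\Lambda W^*$, with $W^*$ lowering $j$ by one.

Fix $x\in(0,1)$ and put $t=x/(1-x)$ and $\omega_j=x^j(1-x)^{w-j}$. Define

$$\mu_q(M)=\sum_j\omega_j\dim K_j^q,\qquad\rho_q(M)=\sum_j\omega_j\operatorname{rank}\partial_j^q.$$

Then

$$\mu_q(M)=t^q\dim M_q-\rho_q(M)-\rho_{q-1}(M).\tag{3}$$

The map $\partial^q$ is defined for any bilinear map $W\otimes M_q\to M_{q+1}$. Its rank is unchanged by rescaling basis vectors of these three spaces, and cannot increase under specialization. In particular, it cannot increase if we make a direct summand of $W$ act by zero.

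We also use that, for fixed $w$ and $i$, as $v\to\infty$ and $j/v\to x$,

$$\binom{v-w}{j-i}\Big/\binom vj\longrightarrow x^i(1-x)^{w-i}.\tag{4}$$

**Lemma 2.1.** *Let $B$ be a finite-dimensional vector space. Let $Z_p\subseteq\Lambda^pV\otimes B$ be subspaces whose direct sum is closed under contraction by $V^*$. Put $u_p=\dim Z_p/\binom vp$. For $1\le p\le p'\le v$ we have $u_{p'}\le u_p$ and $u_{p'}\le u_p^{p'/p}$.*

*Proof.* Choose bases, and order the elements $e_I\otimes b$ first by $b$ and then by $\sum_{i\in I}2^i$. If $e_I\otimes b$ is the leading term of $f$ and $i\in I$, then $e_{I\setminus i}\otimes b$ is the leading term of the contraction of $f$ by $e_i^*$. So for each $b$, the sets $I$ that occur in leading terms form a simplicial complex. Let $\pi_b(p)$ be the proportion of $p$-sets that are faces. Then $u_p=\sum_b\pi_b(p)$.

Lovász's form of the Kruskal–Katona theorem [Lo, Exercise 13.31] says that a complex with $\binom y{p'}$ faces of size $p'$, where $y\ge p'$ is real, has at least $\binom yp$ faces of size $p$. Since $(y-i)/(v-i)$ is nonincreasing in $i$, we get $\pi_b(p')\le\pi_b(p)^{p'/p}$, as in [BT]. Summing over $b$ gives both claims. ∎

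## 3. Reduction to boxes

For $\mathbf a\in\mathbb Z_{>0}^n$ put $|\mathbf a|=a_1\cdots a_n$. Define the *box module*

$$M^{\mathbf a}=\bigoplus_{q\ge0}H^0\big((\mathbb P^1)^n,\mathcal O(qa_1-1,\dots,qa_n-1)\big)$$

over $\operatorname{Sym}W$, where $W=H^0(\mathcal O(a_1,\dots,a_n))$. Thus $M^{\mathbf a}_q$ has the monomial basis $z^u$ with $0\le u_i<qa_i$, and $\dim M_q^{\mathbf a}=q^n|\mathbf a|$. Consider the following statement.

**(Box$_n$)** *For all but finitely many $x\in(0,1)$, and for all $q$, we have $\inf_{\mathbf a}\mu_q(M^{\mathbf a})/|\mathbf a|\le f_{n,q}(x)$.*

**Proposition 3.1.** *(Box$_n$) implies Theorem A in dimension $n$.*

*Proof.* Let $M$ be as in Theorem A, and let $j/v\to x$. For $d\gg0$, Serre vanishing shows that $\mathcal B\otimes L_d^q$ has no higher cohomology for $1\le q\le n$. So $\mathcal B$ is $(n+1)$-regular with respect to $L_d$, and the vanishing holds for all $q\ge1$. Consequently $K^q(M)=0$ for $q>n+1$, and $\dim M_q$ is a polynomial of degree $n$ in $q$ for $q\ge1$. For each fixed $q\ge0$ we have $\dim M_q/h\to q^n$.

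The main claim is that for every fixed $\mathbf a$ and $q$,

$$\liminf_{d\to\infty}\frac{\operatorname{rank}\partial_j^q(M)}{h\binom vj}\ge\frac{\rho_q(M^{\mathbf a})}{|\mathbf a|}.\tag{5}$$

The right side is zero for $q\le0$, so assume $q\ge1$.

*Step 1: passage to monomials.* Choose $m$ and a finite map $\pi:X\to\mathbb P^n$ with $\pi^*\mathcal O(1)=A^m$. Let $\delta>0$ be the generic rank of $\pi_*\mathcal B$. There is an injection $\mathcal O(-c)^{\delta}\to\pi_*\mathcal B$ for some $c\ge0$.

Choose $e=d/m-O(1)$ so that $L_d\otimes A^{-me}$ is globally generated, and choose a section $s$ of it that vanishes at no associated point of $\mathcal B$. Let $\Pi_e$ denote the polynomials of degree at most $e$ in $n$ variables. Multiplication by powers of $s$ gives inclusions

$$\Pi_e\subseteq V,\qquad\Pi_{qe-c}^{\,\delta}\subseteq M_q,$$

which are compatible with multiplication. Moreover $h\sim\delta e^n/n!$.

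To bound the rank from below, we may therefore use $\delta$ copies of the multiplication map $\Pi_e\otimes\Pi_{qe-c}\to\Pi_{(q+1)e-c}$, with a complement of $\Pi_e$ in $V$ acting by zero.

*Step 2: degeneration.* On $\mathbb R_{\ge0}^n$ consider the convex function

$$\phi(y)=\sum_{i=1}^n\sum_{l\ge1}(y_i-la_i)_+.$$

Its domains of linearity are closed boxes with side lengths $a_1,\dots,a_n$. For $u\in\mathbb N^n$ put $u^{(q)}=(u+(\frac12,\dots,\frac12))/q$. This point lies in the interior of exactly one box. Multiply the product $z^b\cdot z^u$ by $\tau^{2\epsilon(b,u)}$, where

$$\epsilon(b,u)=\phi(b)+q\,\phi(u^{(q)})-(q+1)\,\phi\big((b+u)^{(q+1)}\big).$$

For $\tau\ne0$ this only rescales the three monomial bases. The exponent $2\epsilon(b,u)$ is a nonnegative integer. It vanishes exactly when $b$ lies in the box containing $u^{(q)}$, and then $(b+u)^{(q+1)}$ lies in that box too.

So at $\tau=0$ the Koszul map is a direct sum indexed by boxes. A box contained in $\{\sum y_i\le e-c\}$ contributes a copy of the multiplication map of $M^{\mathbf a}$, with the remaining $v-w$ variables acting by zero. The rank of this summand is

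$$\sum_i\operatorname{rank}\partial_i^q(M^{\mathbf a})\binom{v-w}{j-i}.$$

There are $(1+o(1))e^n/(n!\,|\mathbf a|)$ such boxes. Now (5) follows from (4).

*Step 3: the limit.* By (3), (4), (5) and (Box$_n$), for all but finitely many $x$,

$$\limsup\frac{\dim K_j^q(M)}{h\binom vj}\le f_{n,q}(x).\tag{6}$$

The Hilbert series of $M$ is $g_d(z)/(1-z)^{n+1}$, where $\deg g_d\le n+1$ and $g_d/h\to zE_n(z)$ coefficientwise. The Euler characteristic $\sum_q(-1)^q\dim K_j^q$ is the coefficient of $z^j$ in $(1+z)^{v-n-1}g_d(-z)$. Divided by $h\binom vj$, it tends to $\chi_n(x)$ by (1) and (4). At most one $f_{n,q}(x)$ is nonzero, so (6) gives the theorem for these $x$.

*Step 4: the exceptional values of $x$.* Let $B_j^q\subseteq Z_j^q\subseteq C_j^q$ be the boundaries and cycles. We have

$$B_j^0=0,\qquad\dim Z_j^q=\dim B_j^q+\dim K_j^q,\qquad\dim B_j^{q+1}=\dim C_j^q-\dim Z_j^q.$$

Divide $\dim B_j^q$ and $\dim Z_j^q$ by $h\binom v{j-q}$. By induction on $q$, at non-exceptional $x$ these ratios converge to the values of functions that are continuous on all of $(0,1)$. By Lemma 2.1 both ratios are monotone in $j$. So they converge to the same functions at the exceptional $x$ as well. Taking their difference proves the theorem. ∎

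## 4. Segre product with a line

Fix $x$ and $W$. For a finite-dimensional graded vector space $K$ over any field, put

$$\Delta(K)=\sum_j(j-xw)\,\omega_j\dim K_j=D\Big(\sum_j\omega_j\dim K_j\Big).$$

For a finite-dimensional graded $\Lambda W^*$-module $K$, define

$$\Theta^+(K)=\sup\frac{\Delta(K')}s,\qquad\Theta^-(K)=\sup\frac{-\Delta(K'')}s.$$

The suprema run over all field extensions $\mathbf k'$, all $s\ge1$, and all graded submodules $K'$, respectively graded quotients $K''$, of $(K\otimes\mathbf k')^{\oplus s}$. Since $\Delta$ is additive,

$$\Theta^-(K)=\Theta^+(K)-\Delta(K).\tag{7}$$

If $K$ is semistable for the slope $\Delta(K)/\sum_j\omega_j\dim K_j$, then $\Theta^\pm(K)=\Delta(K)_\pm$. This explains the terminology, although we will not use it.

**Proposition 4.1.** *Let $M$ be a graded $\operatorname{Sym}W$-module as in §2, with rows $K^q$, and let $a\ge1$. Put*

$$V=W\otimes H^0(\mathbb P^1,\mathcal O(a)),\qquad M'=\bigoplus_{q\ge0}M_q\otimes H^0(\mathbb P^1,\mathcal O(qa-1)).$$

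*Then the $\operatorname{Sym}V$-module $M'$ satisfies*

$$\mu_q(M')\le a\big(\Theta^+(K^q)+\Theta^-(K^{q-1})\big)+\sqrt{aw}\,\big(\mu_q(M)+\mu_{q-1}(M)\big).$$

*Proof.* On $\mathbb P^1$ consider the Koszul complexes

$$\mathcal C_N^q=\Lambda^{N-q}V\otimes M_q\otimes\mathcal O(qa),$$

with cohomology sheaves $\mathcal K_N^q$. The terms of $\mathcal C_N(-1)$ have no $H^1$, and their sections form the Koszul complex of $M'$. The hypercohomology spectral sequence gives

$$\dim K_N^q(M')=h^0(\mathcal K_N^q(-1))+h^1(\mathcal K_N^{q-1}(-1)).\tag{8}$$

Evaluation gives an exact sequence

$$0\to\mathcal N\to V\otimes\mathcal O\to W\otimes\mathcal O(a)\to0,\qquad\mathcal N\cong\mathcal O(-1)^{aw}.$$

Filter $\Lambda V\otimes\mathcal O$ by the powers of the ideal generated by $\mathcal N$. Since $\mathcal N$ acts by zero on $\bigoplus M_q\otimes\mathcal O(qa)$, this filters the complex $\mathcal C_N$. A local splitting of the sequence splits the filtered complex. Hence $\mathcal K_N^q$ is a filtered vector bundle with graded pieces

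$$\Lambda^i\mathcal N\otimes K_j^q\otimes\mathcal O(ja),\qquad i+j=N.\tag{9}$$

The piece (9) is a direct sum of copies of $\mathcal O(ja-i)$.

Let $\mathcal P_N\subseteq\mathcal K_N^q$ be the subsheaf generated by global sections. It is the sum of the line bundle summands of nonnegative degree, so $h^0(\mathcal K_N^q(-1))=\deg\mathcal P_N$. Give $\mathcal P_N$ the induced filtration. Its graded pieces $\mathcal P_{i,j}$ are subsheaves of (9). Therefore

$$h^0(\mathcal K_N^q(-1))\le\sum_{i+j=N}(ja-i)\operatorname{rank}\mathcal P_{i,j}.\tag{10}$$

Contraction by an element of $V^*$ is a map of sheaves $\mathcal K_N^q\to\mathcal K_{N-1}^q$, so it sends $\mathcal P_N$ into $\mathcal P_{N-1}$. At the generic point $\eta$, the space $\bigoplus_N(\mathcal P_N)_\eta$ is therefore closed under contraction by $V^*\otimes\mathbf k(\eta)$, and in particular by its subspace $(W^*\otimes\mathcal O(-a))_\eta$. This subspace annihilates $\mathcal N_\eta$. So it preserves the filtration and acts on (9), up to sign, through the factor $K^q$.

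It follows that for each $i$, the space $\bigoplus_j(\mathcal P_{i,j})_\eta$ is a graded submodule of a direct sum of $\binom{aw}i$ copies of $K^q\otimes\mathbf k(\eta)$. Thus

$$\sum_j(j-xw)\,\omega_j\operatorname{rank}\mathcal P_{i,j}\le\binom{aw}i\Theta^+(K^q),\qquad\sum_j\omega_j\operatorname{rank}\mathcal P_{i,j}\le\binom{aw}i\mu_q(M).$$

The weight of degree $N=i+j$ for $M'$ is $\omega'_N=\omega_j\,x^i(1-x)^{aw-i}$. Also

$$ja-i=a(j-xw)-(i-xaw).$$

A binomial random variable with parameters $(aw,x)$ has mean absolute deviation at most $\sqrt{aw}$. Summing (10) with these weights gives

$$\sum_N\omega'_N\,h^0(\mathcal K_N^q(-1))\le a\,\Theta^+(K^q)+\sqrt{aw}\,\mu_q(M).$$

By (9), $\sum_N\omega'_N\deg\mathcal K_N^q=a\Delta(K^q)$. Riemann–Roch and (7) then give

$$\sum_N\omega'_N\,h^1(\mathcal K_N^q(-1))\le a\,\Theta^-(K^q)+\sqrt{aw}\,\mu_q(M).$$

Substituting these two bounds in (8) proves the proposition. ∎

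## 5. Almost pure tables have almost semistable rows

**Proposition 5.1.** *Assume Theorem A in dimension $n$. Let $M=M^{(d,\dots,d)}$ be the box module on $Y=(\mathbb P^1)^n$, so that $w=(d+1)^n$. Fix $q$, and fix $x\in(0,1)$ with $\chi_n(x)\ne0$. As $d\to\infty$,*

$$\Theta^\pm(K^q(M))\le w\big((Df_{n,q}(x))_\pm+o(1)\big).$$

*Proof.* By the Künneth formula, $M$ is Cohen–Macaulay of dimension $n+1$ and has regularity at most $n$. Also $M_0=0$. So $\beta_l:=\sum_{q'}\dim K_l^{q'}$ vanishes unless $0<l<w$. Put

$$G=\{\lfloor\xi_{n,i}w\rfloor:0\le i\le n\},\qquad Q(y)=\prod_{l\in G}(y-l).$$

Theorem A applies to $M$, with $\mathcal B=\mathcal O(-1,\dots,-1)$ and $h=d^n\sim w$. It gives

$$\beta_l\Big/\binom wl=o(w)\qquad(l\in G).\tag{11}$$

Choose a compact interval $I\subset(0,1)$ that contains $x$ in its interior and contains no root of $\chi_n$. Let $j/w\in I$. All estimates below are uniform in $j$.

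*Step 1: a test line bundle.* The set $T=\{0,\dots,w\}\setminus(G\cup\{j,j+1\})$ has $w-n-2$ elements. Choose a linear space $\mathbb P^{w-n-2}\subset\mathbb P^{w-1}$ disjoint from $Y$. Multiplication of binary linear forms gives a morphism

$$Z=(\mathbb P^1)^T\to\mathbb P^{w-n-2}$$

that pulls $\mathcal O(1)$ back to $\mathcal O(1,\dots,1)$. Let $\mathcal U$ be the line bundle on $Z$ of degree $b-1$ on the factor indexed by $b\in T$.

By the Künneth formula, $\mathcal U(-l)$ has cohomology in at most one degree. Its total cohomology $U_l$ has dimension

$$\eta_l=\prod_{b\in T}|b-l|.$$

In particular $U_l=0$ for $l\in T$. The spaces $U_j$ and $U_{j+1}$ lie in the same cohomological degree.

*Step 2: pairing with the resolution.* Let $F$ be the minimal free resolution of $M$ over $R=\operatorname{Sym}W$. Pull it back to $Z$ and tensor with $\mathcal U$. The result is exact, because the image of $Z$ misses the support of $M$.

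Let $F^{\le l}$ be the subcomplex generated by the generators of degree at most $l$. The subquotient $F^{\le j+1}/F^{\le j-1}$ is the direct sum, over all rows, of shifts of the two-term complexes

$$K_{j+1}^q\otimes R(-j-1)\to K_j^q\otimes R(-j).$$

By the standard description of the linear part of a minimal resolution [EFS, §3], this map is $\pm\sum_b\iota_b\otimes w_b$. Here $(w_b)$ is a basis of $W$ and $\iota_b$ is contraction by the dual basis vector.

Now take hypercohomology on $Z$ after tensoring with $\mathcal U$. The complex $F$ contributes zero. The complexes $F^{\le j-1}$ and $F/F^{\le j+1}$ together contribute total dimension at most

$$\varepsilon:=\sum_{l\ne j,j+1}\beta_l\eta_l=\sum_{l\in G}\beta_l\eta_l.$$

By the long exact sequences, the middle subquotient also contributes at most $\varepsilon$. Hence the kernel and the cokernel of

$$\sum_b\iota_b\otimes w_b:\ K_{j+1}^q\otimes U_{j+1}\to K_j^q\otimes U_j\tag{12}$$

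both have dimension at most $\varepsilon$.

*Step 3: submodules.* Let $K'$ be a graded submodule of $(K^q\otimes\mathbf k')^{\oplus s}$. The direct sum of $s$ copies of (12) sends $K'_{j+1}\otimes U_{j+1}$ into $K'_j\otimes U_j$. Therefore

$$\eta_{j+1}\dim K'_{j+1}\le\eta_j\dim K'_j+s\varepsilon.\tag{13}$$

For $l\in G\cup\{j,j+1\}$ we have $\eta_l=l!\,(w-l)!/\prod|l-l'|$, where the product runs over the other elements $l'$ of $G\cup\{j,j+1\}$. For $l=j$ or $j+1$, this product is $|Q(l)|$, which has order $w^{n+1}$. For $l\in G$ it has order $w^{n+2}$.

Put $u_j=\dim K'_j/\big(s\binom wj\big)$. Dividing (13) by $s\,w!$ and using (11), we get

$$u_{j+1}\le\frac{Q(j+1)}{Q(j)}\,u_j+o(1).\tag{14}$$

Furthermore,

$$\frac{Q(j+1)}{Q(j)}=1+\frac1w\left(\frac{\chi_n'}{\chi_n}(j/w)+o(1)\right),\qquad0\le u_j\le w\big(f_{n,q}(j/w)+o(1)\big),$$

where the last bound comes from Theorem A. On $I$ we have $f_{n,q}\,\chi_n'/\chi_n=f'_{n,q}$. Hence

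$$u_{j+1}-u_j\le\big(f'_{n,q}(j/w)\big)_++o(1),\tag{15}$$

uniformly in $K'$, $s$ and $\mathbf k'$.

Differentiating $\sum_ju_j\binom wjx^j(1-x)^{w-j}$ gives

$$\frac{\Delta(K')}s=w\,x(1-x)\sum_{j=0}^{w-1}(u_{j+1}-u_j)\binom{w-1}jx^j(1-x)^{w-1-j}.$$

For every $j$ we have $u_j\le w^q\dim M_q$. The total binomial weight of the indices with $j/w\notin I$ is exponentially small in $w$, so those terms are negligible. By (15) and the law of large numbers, $\Delta(K')/s\le w\big((Df_{n,q}(x))_++o(1)\big)$.

*Step 4: quotients.* For a quotient $K''$, the bound on the cokernel of (12) gives

$$\eta_{j+1}\dim K''_{j+1}\ge\eta_j\dim K''_j-s\varepsilon.$$

So (14) holds with the inequality reversed, and (15) becomes $u_{j+1}-u_j\ge-(f'_{n,q}(j/w))_--o(1)$. The same summation gives the bound on $\Theta^-$. ∎

## 6. Proofs of Theorem A and Corollary B

*Proof of Theorem A.* For $n=1$, apply Proposition 4.1 with $W=\mathbf k$ and $M=\operatorname{Sym}W$, so that $M'=M^{(a)}$. The only nonzero row is $K^0=\mathbf k$, in degree $0$. It has $\Theta^+=0$ and $\Theta^-=x(1-x)=f_{1,1}(x)$. Letting $a\to\infty$ proves (Box$_1$). Proposition 3.1 gives the theorem for $n=1$.

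Assume the theorem in dimension $n$, and let $\chi_n(x)\ne0$. Apply Proposition 4.1 to $M=M^{(d,\dots,d)}$, so that $M'=M^{(d,\dots,d,a)}$. Let first $a\to\infty$ and then $d\to\infty$. Proposition 5.1 and (2) give

$$\limsup_{d\to\infty}\ \limsup_{a\to\infty}\frac{\mu_q(M^{(d,\dots,d,a)})}{d^na}\le(Df_{n,q}(x))_++(Df_{n,q-1}(x))_-=f_{n+1,q}(x).$$

This proves (Box$_{n+1}$), and Proposition 3.1 completes the induction. ∎

*Proof of Corollary B.* (1) We have $\chi_n(1-x)=(-1)^{n+1}\chi_n(x)$, so $\xi_{n,n-i}=1-\xi_{n,i}$. For $n$ odd and $q=(n+1)/2$, this gives $\xi_{n,q-1}<\frac12<\xi_{n,q}$. Apply Theorem A at $x=\frac12$, with $h=r+1$ and

$$\binom{r+1}{p+q}\sim2^{r+1}\sqrt{2/(\pi r)}\,\exp(-\alpha^2/2).$$

(2) The module $M$ has codimension $v-n-1$ and regularity at most $n+1$. So its syzygies lie in degrees $0,\dots,v$. By the main theorem of [ES], its Betti table equals $e(M)\sum_Gc_G\pi_G$ with $c_G\ge0$ and $\sum c_G=1$. Here $e(M)\sim n!\,h$ is the multiplicity, and $G$ runs over the subsets $\{g_0<\dots<g_n\}$ of $\{0,\dots,v\}$. The pure table $\pi_G$ has multiplicity one. Its entry of internal degree $j$ is

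$$\frac{(v-n-1)!}{v!}\binom vj\prod_i|j-g_i|,$$

and lies in row $\#\{i:g_i<j\}$.

Let $\nu$ be a weak limit point of the probability measures $\sum_Gc_G\delta_{G/v}$ on $[0,1]^{n+1}$. Theorem A gives

$$f_{n,q}(x)=n!\int\prod_i|x-y_i|\cdot\mathbf 1\big[\#\{i:y_i<x\}=q\big]\,d\nu(y),$$

since the integrand is jointly continuous in $(x,y)$. Apply this to all rational $x$ and all $q$ with $f_{n,q}(x)=0$. For $\nu$-almost every $y$, we find that $\#\{i:y_i<x\}=\#\{i:\xi_{n,i}<x\}$ for all but finitely many rational $x\in(0,1)$. So $\nu$ is the point mass at $(\xi_{n,0},\dots,\xi_{n,n})$. ∎

## 7. The last row of a Veronese embedding

We write $\Pi_e$ for the polynomials of degree at most $e$, and $S_e$ for the forms of degree $e$. We identify a set of monomials with its span. An *order ideal* is a set of monomials closed under division. The letter $c$ denotes positive constants that depend only on the number of variables.

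Let $U,U',B$ be finite-dimensional spaces of polynomials. View $f\in\Lambda(U\oplus U')\otimes B$ as a polynomial function with values in $\Lambda(U\oplus U')$. For a point $y$, let $\iota_y$ and $\iota'_y$ be the contractions with evaluation at $y$ on the first and second summand. Put

$$Z(U,U';B)=\{f:\iota_yf(y)=\iota'_yf(y)=0\text{ for all }y\},\qquad\kappa(U,U';B)=\frac{\dim Z(U,U';B)}{2^{\dim U+\dim U'}}.$$

For $U'=0$, the space $Z$ is the kernel of the Koszul differential. The number $\kappa$ is at most $\dim B$, increases with $B$, and is symmetric in $U$ and $U'$. It is unchanged if $U$ is multiplied by a nonzero polynomial. It is upper semicontinuous in families of subspaces of constant dimension.

The next lemma is a quantitative form of the argument behind Green's vanishing theorem [Gr].

**Lemma 7.1.**

(a) *If $U_0\subseteq U$, then $\kappa(U,U';B)\le\kappa(U_0,U';B)$.*

(b) *Let $U$ and $B$ be sets of monomials. For $0\le i\le g$, let $\Gamma'_i\subseteq\Gamma_i\subseteq U$ be order ideals with $|\Gamma'_i|=i$, $|\Gamma_i|=g$ and $\Gamma'_i\subseteq B$. Then*

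$$\kappa(U,U';B)\le2^{-g}\sum_{i=0}^g\binom gi\,\kappa(U\setminus\Gamma_i,\,U';\,B\setminus\Gamma'_i).$$

*Proof.* Let $\lambda_1,\dots,\lambda_g$ be a basis of $U_0^\perp\subseteq U^*$, and choose dual vectors $e_1,\dots,e_g\in U$. Write $f\in Z(U,U';B)$ as $\sum_Ie_I\wedge f_I$, with $f_I\in\Lambda(U_0\oplus U')\otimes B$. Order the subsets $I$ by decreasing size. The first nonzero coefficient $f_I$ lies in $Z(U_0,U';B)$. This proves (a).

Suppose each $\lambda_b$ is evaluation at a point $y_b$. Then $\iota_{y_b}f(y_b)=0$ shows that $f_I(y_b)=0$ for $b\in I$. Let $B_I\subseteq B$ be the subspace vanishing at these points. We obtain

$$\kappa(U,U';B)\le2^{-g}\sum_I\kappa(U_0,U';B_I).$$

Fix $I$ with $|I|=i$. Consider the tuples $(y_b)$ that impose independent conditions on $U$, whose points indexed by $I$ impose independent conditions on $B$, and that satisfy

$$\kappa(U_0,U';B_I)\le\kappa(U\setminus\Gamma_i,U';B\setminus\Gamma'_i).$$

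They form an open set. It suffices to show that this set is nonempty, because a general tuple then works for all $I$.

Choose distinct scalars $\theta_0,\theta_1,\dots$. Take the points $\tau(\theta_{u_1},\theta_{u_2},\dots)$ for $z^u\in\Gamma_i$, labelled so that $I$ corresponds to $\Gamma'_i$. The divided difference of order $u$ is a combination of evaluations at the points indexed by the divisors of $z^u$. At $\tau=0$ it specializes to the coefficient of $z^u$. So for general $\tau$ the conditions are independent, and $U_0$ and $B_I$ specialize to $U\setminus\Gamma_i$ and $B\setminus\Gamma'_i$. Semicontinuity finishes the proof. ∎

**Lemma 7.2.** *In $m\ge2$ variables, with $e'=\lfloor0.99e\rfloor$ and $e\gg0$,*

$$\kappa(\Pi_{e'},\Pi_{e'};\Pi_e)\le\exp(-ce^m).$$

*Proof.* Apply Lemma 7.1(b) with $\Gamma_i=\Pi_{e'}$, and with $\Gamma'_i$ the first $i$ monomials in an order refining degree. Since $(2/2.97)^m<0.49$, the set $\Gamma'_i$ contains all monomials of degree less than $2e/3$ when $i\ge0.49g$. The terms with $i<0.49g$ contribute at most $\exp(-ce^m)$, by Hoeffding's inequality.

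It remains to bound $\kappa(\Pi_{e'},0;B)$, where $B$ is spanned by the monomials with degrees in $[2e/3,e]$. Homogenize with a new variable $y_1$ and set one of the old variables equal to $1$. In the new coordinates,

$$U=\Pi_{e'},\qquad B=\{b\in\Pi_e:\deg_{y_1}b\le e/3\}.$$

Put $N=\lfloor e/(200m)\rfloor$. Choose $\Omega,T\subset\mathbf k^*$ with $|\Omega|=N$ and $|T|=9e$. For $\theta\in\Omega^{m-1}$ consider the curve through the origin

$$\gamma_\theta(\tau)=(\theta_1\tau^{10},\theta_2\tau,\dots,\theta_{m-1}\tau,\tau).$$

An element of $B$ has degree at most $4e$ in $\tau$ along each such curve.

We claim that the points $\gamma_\theta(\tau)$, for $\tau\in T$ and $\theta\in\Omega^{m-1}$, impose independent conditions on $U$. Fix an integer $l$ with $10mN\le l<10mN+9e$. Consider the monomials $y^u$ with

$$0\le u_1-\lfloor l/10\rfloor+mN<N,\qquad0\le u_2,\dots,u_{m-1}<N,\qquad u_m=l-10u_1-\sum_{i=2}^{m-1}u_i.$$

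All exponents are nonnegative, and the total degree is at most $0.9e+11mN+9\le e'$. These monomials restrict to $\tau^l\theta_1^{u_1}\cdots\theta_{m-1}^{u_{m-1}}$. By Vandermonde's determinant they span $\tau^l$ times all functions on $\Omega^{m-1}$. As $l$ runs over $9e$ consecutive values, we obtain all functions on $T\times\Omega^{m-1}$. This proves the claim.

Extend these evaluations to a basis of $U^*$, and expand $f\in Z(U,0;B)$ as $\sum_Ie_I\otimes f_I$ in the dual basis. As before, $f_I$ vanishes at the points belonging to $I$. If $I$ contains more than $4e$ points of one curve, then $f_I$ vanishes on that curve, and so $f_I(0)=0$.

For a uniformly random $I$, a given curve has at most $4e$ of its $9e$ points in $I$ with probability at most $\exp(-e/18)$. These events are independent for different curves. So the image of the map $f\mapsto f(0)$ has dimension at most $2^{\dim U}\exp(-eN^{m-1}/18)$.

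Both $U$ and $B$ are translation invariant, so the same bound holds for evaluation at any point. An element $f$ is determined by its values at a suitable fixed set of $\dim B$ points. Hence

$$\kappa(U,0;B)\le\dim B\cdot\exp(-eN^{m-1}/18)\le\exp(-ce^m).\qquad∎$$

**Proposition 7.3.** *In $n\ge3$ variables, $\kappa(\Pi_d,0;\Pi_{d-2})\le\exp(-cd^{n-1})$ for $d\gg0$.*

*Proof.* Fix a small $\epsilon>0$ and put $b=\lceil\epsilon d\rceil$. Let $\Sigma$ be the set of monomials of $\Pi_d$ not divisible by $z_1^b$. Then

$$g:=|\Sigma|\sim\big(1-(1-\epsilon)^n\big)d^n/n!.$$

For $0\le i\le g$, let $\Gamma'_i\subseteq\Pi_{d-2}$ be the first $i$ monomials in an order refining degree. Choose an order ideal $\Gamma_i$ of size $g$ with $\Gamma'_i\subseteq\Gamma_i\subseteq\Gamma'_i\cup\Sigma$. Apply Lemma 7.1(b). The terms with $i<g/4$ contribute at most $\exp(-cd^n)$.

Let $i\ge g/4$, and let $j$ be the largest degree in $\Gamma'_i$. Then $j\ge(\epsilon/5)^{1/n}d$. We choose $\epsilon$ so small that this forces $b\le j/100$. We have

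$$\Pi_d\setminus\Gamma_i\supseteq U:=\bigoplus_{a=j+1}^dU_a,\qquad\Pi_{d-2}\setminus\Gamma'_i\subseteq B:=\bigoplus_{e=j}^{d-2}S_e,$$

where $U_a=z_1^bS_{a-b}$. By Lemma 7.1(a), it suffices to bound $\kappa(U,0;B)$.

Multiply the component $U_a\otimes S_e\to S_{a+e}$ by $\tau^{(a-e-1)(a-e-2)}$. The exponent equals

$$(2a^2-3a)+(2e^2+3e+2)-(a+e)^2,$$

so for $\tau\ne0$ this only rescales bases. The exponent is nonnegative, and at $\tau=0$ only the components with $a=e+1$ or $a=e+2$ survive. Their targets $S_{2e+1}$ and $S_{2e+2}$ are all distinct. By semicontinuity,

$$\kappa(U,0;B)\le\sum_{e=j}^{d-2}\kappa(U_{e+1},U_{e+2};S_e).$$

Remove the factor $z_1^b$ and dehomogenize. Since $b\le e/100$, Lemma 7.1(a) and Lemma 7.2, with $m=n-1$, bound each summand by $\exp(-ce^{n-1})$. As $e\ge(\epsilon/5)^{1/n}d$, the proposition follows. ∎

*Proof of Theorem C.* The Veronese ring is Cohen–Macaulay of codimension $r-n$. Its canonical module is $\bigoplus_qH^0(\mathcal O(qd-n-1))$, which vanishes in degrees $q\le0$. Dualizing the minimal resolution gives $k_{p,n}=\dim Z_{r-n-p}$, where $Z_j$ is the part of exterior degree $j$ of $Z(\Pi_d,0;\Pi_{d-n-1})$. Proposition 7.3 now gives the first assertion.

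For the second, note that $k_{p,n}\ne0$ by [EL1, EEL2]. Put $j=r-n-p$, $j'=r-n-p'$ and $u_j=\dim Z_j/\binom vj$. Both $\binom vj$ and $\binom v{j'}$ have order $2^v/\sqrt v$. Hence $u_j\le\exp(-cd^{n-1})$. Also $(j'-j)/j$ is positive and has order $r^{-1/2}\asymp d^{-n/2}$. By Lemma 2.1,

$$\frac{k_{p',n}}{k_{p,n}}=O(1)\,\frac{u_{j'}}{u_j}\le O(1)\,u_j^{(j'-j)/j}\le O(1)\exp(-c'd^{\,n/2-1})$$

for some $c'>0$. This tends to $0$ because $n\ge3$. The Conjecture predicts the nonzero limit $\exp((\alpha^2-\alpha'^2)/2)$. ∎
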